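\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\w}{\wedge}
\newcommand{\lhk}{\mathbin{\lrcorner}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Complete closed $\Gtwo$ solitons]
      {Complete closed $\Gtwo$ solitons\\ over arbitrary four-manifolds}
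\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the bundle of self-dual $2$-forms over \emph{any} oriented
$4$-manifold, compact or not, carries complete expanding solitons of bounded
curvature for the Laplacian flow of closed $\Gtwo$-structures. They are
asymptotic to dilation-invariant closed $\Gtwo$-structures. In particular,
every countable group is the fundamental group of a complete expander.

Moreover, on each of these manifolds and for every $k$, the $k$-jets of complete
expanders fill an open set in the space of $k$-jets of local ones. In this
sense, complete solitons attain the full local generality, 16 functions of
6 variables, found by Bryant.
\end{abstract}

\subjclass{53E99, 53C29}
\keywords{$\Gtwo$-structures, Laplacian flow, expanding solitons}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
The conventions for $\Gtwo$-structures used below are those of
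\cite{Bryant1} and~\cite{Bryant2}.

\subsection{Closed $\Gtwo$-structures}
A definite $3$-form $\sigma$ on a $7$-manifold $M$ determines a metric
$g_\sigma$, a Hodge star $\ast$, a codifferential $\delta$, and a Laplacian
$\Delta=\d\delta+\delta\d$. The map $\beta\mapsto{\ast}(\beta\w\sigma)$ on
$2$-forms has eigenvalues $2$ and $-1$, with eigenprojections $\pi_7$ and
$\pi_{14}$. When $\d\sigma=0$, the tensor $\nabla\sigma$ is linear in the
\emph{torsion} $\tau=\tau(\sigma)=\delta\sigma$, and
\be
\d({\ast}\sigma)=\tau\w\sigma=-{\ast}\tau,\qquad \d\tau=\Delta\sigma .
\ee
The Laplacian flow $\partial\sigma/\partial t=\Delta\sigma$ is designed to find
structures with $\tau=0$, whose metrics have holonomy in $\Gtwo$.

\subsection{Solitons}
The self-similar solutions of this flow come from the following objects.

\begin{definition}
A \emph{$\lambda$-soliton} consists of a closed $\Gtwo$-structure $\sigma$ and a
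vector field $X$ such that $\Delta\sigma=\lambda\sigma+\Lie_X\sigma$, that is,
\be\label{soliton}
\d(\tau-X\lhk\sigma)=\lambda\,\sigma .
\ee
It is an \emph{expander} if $\lambda>0$. It will be called \emph{complete} if
both $g_\sigma$ and $X$ are complete.
\end{definition}

Compact solitons with $\lambda\le0$ are torsion-free \cite{Lin,LotayWei}, and no
compact expander is known. Attention has therefore centered on complete
noncompact solitons. Among these, the expanders are the expected models for the
long-time behavior of the flow and for its emergence from a conical singularity.

The complete examples in the literature come from symmetry or from a reduction
of dimension. They include homogeneous examples \cite{Lauret}, those of
Ball~\cite{Ball} and Fowdar~\cite{Fowdar}, and the cohomogeneity-one solitons on
$\Lambda^2_-S^4$ and $\Lambda^2_-\mathbb{CP}^2$ of Haskins and
Nordstr\"om~\cite{HN} and of Haskins, Juneman, and Nordstr\"om~\cite{HJN}. The
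general theory has mainly concerned uniqueness and compactness of
\emph{gradient} solitons \cite{HKP,LMZ}.

Locally the picture is quite different. Bryant~\cite{Bryant2} proved that
\eqref{soliton} leads to an involutive system whose solutions, modulo
diffeomorphism, depend on 16 functions of 6 variables.

\subsection{Complete solitons}
This contrast raises two questions. Which manifolds carry complete solitons, and
how much of the local generality survives completeness?

This article shows that $\Lambda^2_+T^*N$ carries complete expanders of bounded
curvature for every oriented $4$-manifold $N$ (Theorem~\ref{existence}). Hence
so does every spin $7$-manifold built from handles of index at most two
(Corollary~\ref{topology}). On each of these manifolds, the jets of complete
expanders fill an open set among the jets of local ones
(Theorem~\ref{generality}). The compact problem is not settled here, and the
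method does not apply when $\lambda\le0$.

The construction starts from a soliton on $\Lambda^2_+\bbR^4$ and transplants it
to a greatly magnified $N$. The linearized equation is a system that is not
self-adjoint, and I do not know whether it is invertible on decaying forms. It
becomes surjective once the structure at infinity is allowed to vary. This use
of free asymptotic data, justified by unique continuation, is modeled on the work
of Bernstein and Wang~\cite{BW} on mean curvature flow. The function spaces are
in the spirit of Deruelle's~\cite{Deruelle}.

By scaling, it is enough to treat $\lambda=3$.

\section{Basic identities}

In this section, the soliton equation is replaced by an elliptic system. The
gauge is a version, at the level of $2$-forms, of the one used by Bryant and
Xu~\cite{BryantXu}.

\subsection{The variation of the torsion}
Let $\sigma$ be closed, and decompose a closed $3$-form by type as
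$\theta=h\,\sigma+{\ast}(v\w\sigma)+\theta_{27}$, where $h$ is a function and $v$
is a $1$-form. The derivative of ${\ast}\sigma$ in the direction $\theta$ is
${\ast}\bigl(\frac43h\,\sigma+{\ast}(v\w\sigma)-\theta_{27}\bigr)$; see
\cite[\S10.3]{Joyce}. Also,
$$
\delta(h\sigma)=h\tau-\nabla h\lhk\sigma,\qquad
{\ast}(\d v\w\sigma)=3\pi_7\d v-\d v .
$$
Differentiating $\tau=-{\ast}\d{\ast}\sigma$ therefore gives
\be\label{taudot}
\dot\tau(\theta)=-\delta\theta+2\,\d v+W(\theta)\lhk\sigma+B(\tau,\theta).
\ee
Here $B$ is a universal bilinear expression, and the vector field $W(\theta)$ is
defined by
$$
W(\theta)\lhk\sigma=-\tfrac73\,\nabla h\lhk\sigma-6\,\pi_7\d v .
$$

The operator $Y\mapsto W(\Lie_Y\sigma)$ on vector fields has the symbol of
$\Delta$. Indeed, $\dot\tau(\Lie_Y\sigma)=\Lie_Y\tau$, so applying $\d$ to
\eqref{taudot} gives $\Lie_W\sigma=\Delta\Lie_Y\sigma$ modulo terms of order at
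most two in $Y$, and $Y\mapsto\Lie_Y\sigma$ has injective symbol.

\subsection{An elliptic system}
Fix an exact $\Gtwo$-structure $\sigma=\d\alpha$ and a vector field $X$. For a
$2$-form $\gamma$ with $\theta=\d\gamma$ small, set
\be\label{Phi}
\Phi(\gamma)=\tau(\sigma{+}\theta)-3(\alpha{+}\gamma)
-\bigl(X{+}W(\theta)\bigr)\lhk(\sigma{+}\theta)
-\d\bigl(2v+\delta\gamma+X\lhk\gamma\bigr),
\ee
where $W$, $v$, and $\delta$ are computed with $\sigma$.

\begin{proposition}\label{gauge}
If $\Phi(\gamma)=0$, then $\bigl(\sigma+\d\gamma,\,X+W(\d\gamma)\bigr)$ is a
$3$-soliton. Moreover, $\Phi(\gamma)=\Phi(0)+P\gamma+Q_\sigma(\d\gamma)$, where
\be\label{P}
\begin{aligned}
\Phi(0)&=\tau-X\lhk\sigma-3\alpha,\\
P\gamma&=A_\sigma\gamma-(\Lie_X+3)\gamma,\qquad
A_\sigma\gamma=-\Delta\gamma+B(\tau,\d\gamma),\\
Q_\sigma(\theta)&=Q_1(\theta)\cdot\nabla\theta+Q_2(\theta)\cdot\tau .
\end{aligned}
\ee
Here $Q_1$ and $Q_2$ are universal smooth functions with
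$Q_i(\theta)=O(|\theta|^i)$.
\end{proposition}

\begin{proof}
The exterior derivative of $\Phi(\gamma)=0$ is \eqref{soliton}. The formula for
$P$ follows from \eqref{taudot}. What remains is
$\tau(\sigma{+}\theta)-\tau-\dot\tau(\theta)-W(\theta)\lhk\theta$, which has the
stated form.
\end{proof}

Note that $X$, which will be unbounded, does not appear in $Q_\sigma$.

\section{The model soliton}

\subsection{An ordinary differential equation}
Let $M_0=\bbR^3\times\bbR^4$ have coordinates $(z,y)$. Identify it with
$\Lambda^2_+T^*\bbR^4$ by means of the basis
$$
\omega_1=\d y^{12}+\d y^{34},\qquad\omega_2=\d y^{13}-\d y^{24},\qquad
\omega_3=-\d y^{14}-\d y^{23}.
$$
Put $n=z/|z|$, let $\nu=\frac12\,n\cdot(\d n\times\d n)$ be the area form of
$S^2$, and set
$$
\eta=\textstyle\sum n_i\,\omega_i,\qquad \psi=\sum(n\times\d n)_i\w\omega_i .
$$
Then $\d\psi=2\,\nu\w\eta$ and $\eta\w\d\eta=\nu\w\d\eta=0$. Given positive
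functions $a$ and $c$ of a radial variable $t$, there is a $\Gtwo$-structure with
metric $\d t^2+a^2g_{S^2}+c^2|\d y|^2$ and
\be
\begin{aligned}
\sigma_0&=\d t\w(a^2\nu+c^2\eta)+ac^2\,\d\eta,\\
{\ast}\sigma_0&=\tfrac12c^4\eta^2+a^2c^2\,\nu\w\eta+ac^2\,\d t\w\psi .
\end{aligned}
\ee
This is the ansatz of Bryant and Salamon~\cite{BS} over a flat base.
Ball~\cite{Ball} used it to find solitons with $\lambda=0$.

The form $\sigma_0$ is closed when $(ac^2)'=c^2$, that is, when
\be\label{closed}
2c'/c=q,\qquad\text{where}\quad q=(1-a')/a .
\ee
In that case, relate $t$ to $z$ by $|z|=ac^2$. Then $\sigma_0=\d\alpha_0$, where
\be\label{alpha}
\alpha_0=b\,\nu+|z|\,\eta,\qquad b'=a^2 .
\ee
Furthermore, $\d{\ast}\sigma_0=q\,\d t\w(c^4\eta^2-a^2c^2\,\nu\w\eta)$, so the
torsion is
\be\label{tau0}
\tau_0=q\,(c^2\eta-2a^2\nu).
\ee
For $X=u\,\partial_t$, the equation $\tau_0-X\lhk\sigma_0=3\alpha_0$ now reads
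\be\label{ub}
u=q-3a,\qquad b=a^3-a(1-a').
\ee

\begin{proposition}\label{model}
Equations \eqref{closed}, \eqref{alpha}, and \eqref{ub} have a solution for which
$(\sigma_0,X)$ is a complete real-analytic $3$-soliton on $M_0$. It has $c\ge1$.
There are constants $t_0$ and $c_0>0$ such that, as $\rho=t+t_0\to\infty$,
\be\label{asymp}
a=\tfrac13\rho+O(\rho^{-1}),\qquad c=c_0\rho+O(\rho^{-1}),\qquad
u=-\rho+O(\rho^{-1}),
\ee
and these estimates may be differentiated any number of times.
\end{proposition}

\begin{proof}
Look for a solution with $a'=p(s)$, where $s=a^2$. With $b$ given by \eqref{ub},
the condition $b'=a^2$ becomes
\be\label{ode}
s\,\frac{\d p}{\d s}=\frac{1-p}{2}+s\,\frac{1-3p}{2p}.
\ee
At $(s,p)=(0,1)$, this has a regular singular point with exponent $-\frac12$.
Since that is not a positive integer, there is an analytic solution
$p=1-\frac23s+\cdots$. For $s>0$, the right side of \eqref{ode} is negative at
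$p=1$ and positive at $p=\frac13$. Thus the solution exists for all $s>0$ and
satisfies $\frac13<p<1$.

The function $e=p-\frac13$ satisfies $\d e/\d s=(1-p)/(2s)-3e/(2p)$, so
$e=O(s^{-1})$. Differentiating $j$ times and arguing by induction gives
$$
e^{(j+1)}=-\Bigl(\frac1{2s}+\frac1{2p^2}\Bigr)e^{(j)}+O(s^{-j-1}),
$$
and hence $e^{(j)}=O(s^{-j-1})$.

Now solve $a'=p(a^2)$ with $a(0)=0$, and \eqref{closed} with $c(0)=1$. The
estimates on $e$ give \eqref{asymp}, and $c\ge1$ because $q\ge0$. The functions
$a$, $q$, $u$, $b$, and $ac^2$ are odd and analytic in $t$, while $c$ is even.
Also $a'(0)=1$ and $b=\frac13t^3+\cdots$. Since $|z|\eta$ and $|z|^3\nu$ are
polynomial in $z$, both $\alpha_0$ and $X$ are analytic across $z=0$. There
$\sigma_0=\d z^{123}+\sum\d z^i\w\omega_i$, which is definite. Completeness
follows from $c\ge1$ and \eqref{asymp}.
\end{proof}

Set $r=\sqrt{1+a^2}$. By \eqref{asymp}, the model has bounded geometry,
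$Xr/r=-1+O(r^{-2})$, and, for all $j\ge0$,
\be\label{decay}
|\nabla^j\tau_0|+|\nabla^j\d y^i|\le C_j\,r^{-1-j},\qquad
|\nabla^j\Rm|+|\nabla^j(\nabla X+I)|\le C_j\,r^{-2-j}.
\ee
All of these data descend to $M_\Gamma=\bbR^3\times(\bbR^4/\Gamma)$ for any
lattice $\Gamma\subset\bbR^4$.

\subsection{Rescaling}
For $0<T\le1$, let $\Psi_T$ be the flow of $X$ for time $\frac12\log T$. Where
$r$ is large, it multiplies $r$ by about $T^{-1/2}$. For a $\Gtwo$-structure
$\sigma$ and a $2$-form $\gamma$, write
$$
\sigma_T=T^{3/2}\,\Psi_T^*\sigma,\qquad\gamma_T=T^{3/2}\,\Psi_T^*\gamma .
$$
Since $A_\sigma$ scales like a Laplacian,
\be\label{rescale}
\bigl(A_{\sigma_T}-2\,\partial_T\bigr)\gamma_T=T^{1/2}\,\Psi_T^*(P\gamma).
\ee
When $\sigma$ is the model, $2\,\partial_T\sigma_T=\Delta\sigma_T$. By
\eqref{asymp}, on $\{z\ne0\}$ this family of $\Gtwo$-structures extends smoothly
to $T=0$.

\subsection{Function spaces}
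Let $\|\cdot\|_k$ be the uniform $C^{k,1/2}$ norm, with H\"older quotients taken
at unit scale. Define Banach spaces $\cE$, $\cD$, and $\cD'$ of $2$-forms by
\be
\begin{aligned}
\|f\|_{\cE}&=\|rf\|_0,\\
\|\gamma\|_{\cD}&=\sup r^{-1}|\gamma|+\sup|\nabla\gamma|
+\|r\nabla^2\gamma\|_0+\|r(\Lie_X+3)\gamma\|_0,\\
\|\gamma\|_{\cD'}&=\|r\gamma\|_2+\|r\,\Lie_X\gamma\|_0 .
\end{aligned}
\ee
Let $\cH$ consist of the smooth $2$-forms $\gamma$ such that
$|\nabla^j\gamma|\le C_j\,r^{1-j}$ for all $j$ and $(\Lie_X+3)\gamma=0$ wherever
$r$ exceeds some constant. Both $\cD'$ and $\cH$ lie in $\cD$. The elements of
$\cD'$ leave the structure at infinity alone, and those of $\cH$ may change it.

Let $P_0$ be the operator $P$ of the model. By \eqref{decay}, it is bounded from
$\cD$ to $\cE$. Since $Xy^i=0$, all four spaces are preserved under
multiplication by a bounded function of $y$ with bounded derivatives.

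\section{The linearized equation}

The goal of this section is a right inverse for $P_0$.

\subsection{An invertible modification}

\begin{proposition}\label{coercive}
There is a smooth function $\zeta$ of $r$, vanishing for large $r$, such that
$P_0-\zeta:\cD'\to\cE$ is an isomorphism, on $M_0$ and on every $M_\Gamma$. Its
inverse $G$ also satisfies $\sup|Gf|\le2\sup|f|$.
\end{proposition}

\begin{proof}
By the Weitzenb\"ock formula and \eqref{decay}, for $i=0,1$ the operator
$S=r^i(P_0-\zeta)r^{-i}$ has the form
$$
S\gamma=-\nabla^*\nabla\gamma-\nabla_X\gamma-(1+i+\zeta)\gamma
+O(r^{-1})\cdot\nabla\gamma+O(r^{-2})\cdot\gamma .
$$
Choose $\zeta\ge0$ large on a large range of $r$. Absorbing the first-order term
into $|\nabla\gamma|^2$ then gives
\be\label{maxprin}
\tfrac12\bigl(-\nabla^*\nabla-\nabla_X\bigr)|\gamma|^2
\ge\tfrac12|\gamma|^2-|\gamma|\,|S\gamma| .
\ee
Thus the Dirichlet problem for $S\gamma=f$ on a smooth bounded domain has a
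unique solution, and $\sup|\gamma|\le2\sup|f|$. Exhausting $M_0$ gives a global
solution with the same bound.

The function $\mu=\log r+\sqrt{1+|y|^2}$ is proper, and
$(\nabla^*\nabla+\nabla_X)\mu$ is bounded. Applying \eqref{maxprin} at a maximum
of $|\gamma|^2-\epsilon\mu$ and letting $\epsilon\to0$ shows that bounded
solutions are unique. In particular, periodic data have periodic solutions.

For the H\"older estimate, pull the equation back by the flow of $X$ for times in
$[-1,1]$. The term $\Lie_X\gamma$ becomes a time derivative. Since $\nabla X$ and
its derivatives are bounded, the result is a uniformly parabolic system with
scalar principal part and uniformly smooth coefficients. Its right side is
bounded in $C^{0,1/2}$ in space, uniformly in time. The interior Schauder
estimate for such data~\cite{Brandt} gives
$\|\gamma\|_2\le C(\|f\|_0+\sup|\gamma|)$, and the equation then bounds
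$\|\Lie_X\gamma\|_0$. The case $i=1$ is the first assertion, and the case $i=0$
gives the second.
\end{proof}

\subsection{Unique continuation from infinity}
The next result is a backward uniqueness statement of the kind found in
\cite{ESS,KW,HKP}. Its last step uses an energy method that goes back to
Kato~\cite{Kato}. Let $o\in M_\Gamma$ be the origin.

\begin{proposition}\label{uc}
Let $\Lambda$ be a linear functional on the smooth elements of $\cE(M_\Gamma)$.
Suppose that, for some compact set $K$ and some $j$,
\be\label{order}
|\Lambda(f)|\le C\bigl(\|f\|_{C^j(K)}+\sup|f|\bigr),
\ee
and that $\Lambda(P_0\gamma)=0$ for every $\gamma\in\cH$ that vanishes near $o$.
Then $\Lambda$ is a distribution supported at $o$.
\end{proposition}

\begin{proof}
Elements of $\cE$ tend to zero at infinity, so \eqref{order} shows that $\Lambda$
is determined by its values on compactly supported forms. By elliptic
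regularity, $\Lambda(f)=\int\kappa\w f$ for $f$ vanishing near $o$, where
$\kappa$ is a real-analytic $5$-form on $M_\Gamma\setminus\{o\}$ satisfying
\be\label{adjoint}
A^\dagger_{\sigma_0}\kappa+(\Lie_X-3)\kappa=0 .
\ee
Here $\dagger$ denotes the transpose under the wedge pairing. By \eqref{order},
$\kappa$ is integrable near infinity. By analyticity, it suffices to show that
$\kappa$ vanishes near infinity.

\emph{Step 1: $\kappa$ has a limit at infinity.}
Put $\kappa_T=T^{-3/2}\Psi_T^*\kappa$, and let $\sigma_T$ be the rescalings of
the model. Equation \eqref{adjoint} becomes
\be\label{backward}
2\,\partial_T\kappa_T=-A^\dagger_{\sigma_T}\kappa_T ,
\ee
which is parabolic in the direction of decreasing $T$. On a fixed annulus
$\{1<r_1\le r\le r_2\}$, the $L^1$ norm of $\kappa_T$ is $O(T^{-1/2})$, and this
is integrable in $T$. Interior parabolic estimates therefore bound all
derivatives of $\kappa_T$ on smaller annuli, up to the final time $T=0$. So
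$\kappa_T$ converges smoothly on $\{z\ne0\}$ to a form $\kappa_\infty$, which
satisfies $\Lie_X\kappa_\infty=3\kappa_\infty$.

\emph{Step 2: the limit is zero.}
Let $\gamma_\infty$ be a smooth $2$-form on $\{z\ne0\}$ with
$(\Lie_X+3)\gamma_\infty=0$. Cut it off near $z=0$ to obtain $\gamma\in\cH$. Let
$\chi$ be a compactly supported function of $r$ that equals $1$ near $z=0$, and
put $\chi_T=\chi\circ\Psi_T^{-1}$. Then $\int\kappa\w P_0(\chi_T\gamma)=0$, while
$\int\kappa\w\chi_TP_0\gamma\to\Lambda(P_0\gamma)=0$ as $T\to0$. Subtracting and
pulling back by $\Psi_T$ gives
$$
0=\lim_{T\to0}\int\kappa_T\w\bigl(T\,[A_{\sigma_T},\chi]-X\chi\bigr)\gamma_T
=-\int(X\chi)\,\kappa_\infty\w\gamma_\infty .
$$
The $7$-form $\kappa_\infty\w\gamma_\infty$ is invariant under $X$. So the last
integral is, up to sign, the integral of $X\lhk(\kappa_\infty\w\gamma_\infty)$
over a level set of $r$. Along that level set $\gamma_\infty$ is arbitrary, and
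hence $\kappa_\infty=0$.

Integrating \eqref{backward} repeatedly from $T=0$ now shows that $\kappa_T$ and
its derivatives are $O(T^i)$ for every $i$. In other words, $\kappa$ and its
derivatives decay faster than every power of $\rho$.

\emph{Step 3: rapid decay forces vanishing.}
Let a prime denote $\nabla_{\partial_t}$, and let $D$ be the covariant derivative
along the level sets of $\rho$. Their shape operators are
$\rho^{-1}I+O(\rho^{-3})$. Their volume forms are constant multiples of one fixed
measure on $S^2\times\bbR^4/\Gamma$, whose $L^2$ norm will be written
$\|\cdot\|$. By \eqref{adjoint} and \eqref{asymp},
$$
|\kappa''-\rho\,\kappa'-D^*D\kappa|
\le C\bigl(|\kappa|+\rho^{-1}|\nabla\kappa|\bigr).
$$
Let $\phi=\log\rho+\rho^{-1}$. For a large parameter $m$, put
$V=\mathrm{e}^{m\phi}\kappa$ and $U=m^2\phi'^2+m\rho\,\phi'$. Then
$$
\bigl|V''-(\rho+2m\phi')V'+UV-D^*DV\bigr|
\le C\bigl((1+m\rho^{-2})|V|+\rho^{-1}|V'|+\rho^{-1}|DV|\bigr),
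$$
where, from now on, constants do not depend on $m$. Also,
$$
\bigl(\|DV\|^2\bigr)'=2\langle D^*DV,V'\rangle
-\bigl(2\rho^{-1}+O(\rho^{-3})\bigr)\|DV\|^2+O(\rho^{-2})\|V\|\,\|DV\| .
$$

Differentiate $E=\|V'\|^2+U\|V\|^2-\|DV\|^2$. The result contains the term
$2\rho\|V'\|^2$, which absorbs the factors $V'$ in the errors. So, for some $C_1$
and all large $\rho$,
$$
E'\ge\bigl(U'-C_1\rho^{-1}-C_1m^2\rho^{-5}\bigr)\|V\|^2+\vartheta\,\|DV\|^2,
\qquad\vartheta=2\rho^{-1}-C_1\rho^{-3}>0 .
$$
Since $\rho^2U=m^2(1-\rho^{-1})^2+m(\rho^2-\rho)$, one has, for $\rho\ge2$,
$$
U'+\vartheta U\ge m^2\rho^{-4}+m\rho^{-1}-C_1(m^2\rho^{-5}+m\rho^{-3}).
$$
Hence there are $\rho_0$ and $m_0$ such that $E'+\vartheta E\ge0$ whenever
$\rho\ge\rho_0$ and $m\ge m_0$.

The function $E\exp\int\vartheta$ is thus nondecreasing, and it tends to zero by
Step~2. Therefore $E\le0$, so that $U\|\kappa\|^2\le\|D\kappa\|^2$ for
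$\rho\ge\rho_0$. Letting $m\to\infty$ gives $\kappa=0$ there.
\end{proof}

\subsection{Surjectivity}

\begin{proposition}\label{periodic}
On each $M_\Gamma$ the following hold.
\begin{enumerate}
\item[(a)] $P_0(\cD'+\cH)=\cE$.
\item[(b)] Every formal power series solution of $P_0\gamma=0$ at $o$ agrees, to
any prescribed finite order, with a global solution in $\cD'+\cH$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $M_\Gamma$ the operator $\zeta G$ is compact, so $P_0G=1+\zeta G$ has closed
range of finite codimension. If (a) fails, there is then a nonzero bounded
functional $\Lambda$ on $\cE$ that annihilates $P_0(\cD'+\cH)$. It satisfies
$\Lambda(f)=-\Lambda(\zeta Gf)$. The bound on $\sup|Gf|$ and interior estimates
give \eqref{order}.

By Proposition~\ref{uc}, the distribution defined by $\Lambda$ is supported at
$o$. It solves an elliptic equation, so it vanishes. Each $\zeta Gf$ is a
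compactly supported form of class $C^2$, and so is a limit of test forms in
$\cE$. Hence $\Lambda=0$, a contradiction.

For (b), let $J$ be a linear functional on jets of some fixed order at $o$ that
annihilates all global solutions in $\cD'+\cH$. It suffices to show that $J$
annihilates every formal solution. By (a), the rule
$\Lambda(P_0\gamma)=J(\gamma)$ defines a functional on the smooth elements of
$\cE$.

Since $P_0$ is Fredholm on $\cD'$, it has a bounded right inverse $R_\Gamma$ with
values in the sum of $\cD'$ and a finite-dimensional subspace of $\cH$. Then
$\Lambda(f)=J(Gf-R_\Gamma\zeta Gf)$, and interior estimates again give
\eqref{order}. By Proposition~\ref{uc}, $\Lambda$ is supported at $o$. If
$\gamma$ is a test form whose Taylor series at $o$ is a formal solution, then
$J(\gamma)=\Lambda(P_0\gamma)=0$.
\end{proof}

\begin{proposition}\label{inverse}
On $M_0$, the operator $P_0$ has a bounded right inverse $R=R'+R'':\cE\to\cD$.
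Here $R':\cE\to\cD'$ is bounded, and $R''$ takes values in $\cH$. The constants
in the definition of $\cH$ are uniform for $\|f\|_\cE\le1$.
\end{proposition}

\begin{proof}
Complexify, and use the subscript `inv' for forms invariant under translation in
$y$. For $\xi\in\bbR^4$, the operator
$P_\xi=\mathrm{e}^{-i\xi\cdot y}P_0\,\mathrm{e}^{i\xi\cdot y}$ acts on such forms
and is polynomial in $\xi$.

Choose $\Gamma$ so that $\mathrm{e}^{i\xi\cdot y}$ is periodic, apply
Proposition~\ref{periodic}(a), and take a Fourier coefficient. This shows that
$P_\xi$ maps $\cD'_{\rm inv}\oplus H$ onto $\cE_{\rm inv}$ for some
finite-dimensional $H\subset\cH_{\rm inv}$, with a bounded right inverse. Having
a bounded right inverse is an open condition. So, for $\xi$ in any given bounded
open set, one space $H$ suffices, and a partition of unity provides right
inverses $R_\xi$ that are smooth in $\xi$.

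Let $\Sigma$ be convolution in $y$ with an approximate identity whose Fourier
transform is smooth and compactly supported. The forms $\zeta Gf$ with
$\|f\|_\cE\le1$ are bounded in $C^2$, and $r$ is bounded on their supports. So
$\Sigma$ can be chosen with $\|(1-\Sigma)\zeta G\|\le\frac12$ on $\cE$. Choose
$\varpi\in C_c^\infty(\bbR^4)$ equal to $1$ near the support of that Fourier
transform.

For $f$ in the image of $\Sigma$, let $f_{y'}\in\cE_{\rm inv}$ agree with $f$
along the fiber over $y'$. Define
$$
R_1f=\int k(y-y')\,f_{y'}\,\d y',\qquad\text{where}\quad
k(y)=(2\pi)^{-4}\int\mathrm{e}^{i\xi\cdot y}\varpi(\xi)R_\xi\,\d\xi .
$$
The kernel $k$ is a Schwartz function with values in the bounded operators from
$\cE_{\rm inv}$ to $\cD'_{\rm inv}\oplus H$. So $R_1f$ is a function of $y$ with
values in $\cD'_{\rm inv}\oplus H$, and each of its derivatives is bounded by a
multiple of $\|f\|_\cE$. By \eqref{decay}, its two components lie in $\cD'$ and
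$\cH$, with the required bounds. By Fourier inversion, $P_0R_1f=f$.

Finally, $P_0(G-R_1\Sigma\zeta G)=1+(1-\Sigma)\zeta G$, which is invertible.
Compose with its inverse and take real parts.
\end{proof}

\section{Existence and generality}

\subsection{Approximate solitons}
Let $N$ be a connected oriented $4$-manifold without boundary. Fix a metric $g$
on $N$ of \emph{bounded geometry}: complete, with positive injectivity radius,
and with the curvature and all of its derivatives bounded. Such a metric always
exists~\cite{Greene}.

Give $N$ the metric $L^2g$, with $L$ large, and let $M=\Lambda^2_+T^*N$. This is
the bundle associated to the oriented orthonormal frames by the action of
$\SO(4)$ on the span of the $\omega_i$. So $|z|$, $t$, $r$, the radial field
$X=u\,\partial_t$, and the tautological form $|z|\eta$ make sense on $M$. So does
$\nu$, once $\d n$ is replaced by the covariant differential of the Levi-Civita
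connection. With the function $b$ of Proposition~\ref{model}, set
$$
\alpha=b\,\nu+|z|\,\eta,\qquad\sigma=\d\alpha .
$$
The forms $\nu$ and $\eta$ are pulled back from the unit sphere bundle. Hence,
exactly as in the model,
\be\label{exact}
X\lhk\sigma+3\alpha=(\Lie_X+3)\alpha=q\,(c^2\eta-2a^2\nu).
\ee

Let $\ell$ be a second large number. Below, $\epsilon$ denotes quantities that
can be made arbitrarily small by choosing first $\ell$ and then $L$ large. The
constants $C$ do not depend on these choices.

Over any ball of radius $4\ell$ in $N$, normal coordinates and a radially
parallel frame identify $M$ with a part of $M_0$, preserving $r$ and $X$. As
$L\to\infty$, the coframe tends to $\d y$ and the connection form tends to zero
in $C^\infty$, uniformly over all such balls. Thus, for $j$ in any fixed finite
range,
\be\label{close}
|\nabla^j(\alpha-\alpha_0)|\le\epsilon\,r^{1-j},\qquad
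|\nabla^j(\Lie_X+3)(\alpha-\alpha_0)|\le\epsilon\,r^{-1-j}.
\ee
Indeed, for large $r$, these two differences are combinations of small forms on
$S^2\times\bbR^4$ with coefficients of order $\rho^3$ and $\rho$, respectively.
Near $z=0$, they are combinations, with smooth coefficients, of the changes in
the polynomial forms $|z|\eta$ and $|z|^3\nu$. For every $j$, the same bounds
hold with some constant in place of $\epsilon$.

It follows that $\sigma$ is definite and $g_\sigma$ is complete. Define $\Phi$,
$P$, and the function spaces on $M$ using $(\sigma,X)$. In the charts, the norms
are uniformly equivalent to those of the model, and $P-P_0:\cD\to\cE$ has norm at
most $\epsilon$, because the term $\Lie_X+3$ is common to both. By \eqref{P},
\eqref{exact}, and \eqref{close}, one has $\|\Phi(0)\|_\cE\le\epsilon$. Also, for
small $\gamma_1,\gamma_2\in\cD$,
\be\label{quadratic}
\|Q_\sigma(\d\gamma_1)-Q_\sigma(\d\gamma_2)\|_\cE
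\le C\bigl(\|\gamma_1\|_\cD+\|\gamma_2\|_\cD\bigr)\|\gamma_1-\gamma_2\|_\cD .
\ee

\subsection{Existence}
Everything is now in place for the main result.

\begin{theorem}\label{existence}
Let $N$ be any connected oriented $4$-manifold without boundary. Then
$M=\Lambda^2_+T^*N$ carries a complete $3$-soliton $(\hat\sigma,\hat X)$ that is
not torsion-free and has the following properties.
\begin{enumerate}
\item[(i)] The function $r$ is comparable to one plus the distance to the zero
section, and, for all $j\ge0$,
$$
|\nabla^j\tau(\hat\sigma)|\le C_j\,r^{-1-j},\qquad
|\nabla^j\Rm(g_{\hat\sigma})|\le C_j\,r^{-2-j}.
$$
\item[(ii)] On the complement of the zero section there is a closed
$\Gtwo$-structure $\sigma_\infty$ with $\Lie_X\sigma_\infty=-3\sigma_\infty$ such
that, as $r\to\infty$,
$$
|\nabla^j(\hat\sigma-\sigma_\infty)|=O(r^{-2-j}),\qquad
|\nabla^j(\hat X-X)|=O(r^{-1-j}).
$$
\end{enumerate}
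Given any metric $g$ of bounded geometry on $N$, the soliton can be chosen so
that the metric induced on the zero section is as close as desired, in the
bi-Lipschitz sense, to a constant multiple of $g$.
\end{theorem}

\begin{proof}
The first task is to invert $P$. Choose functions $\chi_i$ on $N$ with
$\sum\chi_i^2=1$, supported in balls of radius $2\ell$ with uniformly bounded
overlap, and with $j$-th derivatives $O(\ell^{-j})$. On $M$, they satisfy
$X\chi_i=0$ and $|\nabla^j\chi_i|\le C_j\ell^{-1}r^{-j}$ for $j\ge1$. So
$[P,\chi_i]:\cD\to\cE$ has norm $O(\ell^{-1})$.

Using Proposition~\ref{inverse} in each chart, set
$\cR_1f=\sum\chi_iR(\chi_if)$. Then
$$
P\cR_1f-f=\sum_i\bigl([P,\chi_i]+\chi_i(P-P_0)\bigr)R(\chi_if),
$$
which has norm at most $\epsilon\|f\|_\cE$. Hence $\cR=\cR_1(P\cR_1)^{-1}$ is a
right inverse for $P$. It has norm at most $C$ and takes values in $\cD'+\cH$.

For later use, I solve the nonlinear equation with a parameter. Let
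$\gamma_1\in\cD'+\cH$ be small in $\cD$, with $\|P\gamma_1\|_\cE\le\epsilon$.
(For the present theorem, $\gamma_1=0$ will do.) By \eqref{quadratic}, the map
$$
f\longmapsto-\Phi(0)-P\gamma_1-Q_\sigma(\d\gamma_1+\d\cR f)
$$
is a contraction of a small ball in $\cE$. Its fixed point depends continuously
on $\gamma_1$ and gives a form $\gamma=\gamma_1+\cR f$ with
\be\label{solution}
\Phi(\gamma)=0,\qquad
\|\gamma-\gamma_1\|_\cD\le C\bigl(\epsilon+\|\gamma_1\|_\cD^2\bigr).
\ee
This is a quasilinear elliptic system, so $\gamma$ is smooth, with uniform bounds
on each derivative wherever $r$ is bounded.

By Proposition~\ref{gauge}, $\hat\sigma=\sigma+\d\gamma$ and
$\hat X=X+W(\d\gamma)$ form a $3$-soliton. Since $\d\gamma$ is small in $C^1$,
the metric is complete, the torsion is close to \eqref{tau0}, and the induced
metric on the zero section is close to $L^2g$. The field $\hat X$ grows at most
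linearly, so it is complete.

It remains to examine the behavior for large $r$. Write
$\gamma=\gamma'+\gamma''$ with $\gamma'\in\cD'$ and $\gamma''\in\cH$. Fix an
annulus $\{r_1<r<4r_1\}$ far enough out that $\gamma''_T=\gamma''$ there for all
$T\le1$. By \eqref{exact}, $\partial_T\sigma_T$ is bounded on the annulus,
together with all spatial derivatives. So is $T^{1/2}\Psi_T^*\Phi(0)$, by
\eqref{close}. According to \eqref{rescale},
\be\label{parabolic}
2\,\partial_T\gamma'_T=A_{\sigma_T}(\gamma'_T+\gamma'')
+Q_{\sigma_T}(\d\gamma'_T+\d\gamma'')+T^{1/2}\,\Psi_T^*\Phi(0).
\ee

Because $\gamma'\in\cD'$, one has $|\nabla^j\gamma'_T|=O(T^{1-j/2})$ for $j\le2$.
So $\gamma'_T$ has zero initial value and bounded second derivatives. The
principal part of \eqref{parabolic} is uniformly close to that of the heat
equation. Apply the local parabolic $L^p$ estimates, for all finite $p>1$, to the
successive spatial derivatives of \eqref{parabolic}. They bound every spatial
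derivative of $\gamma'_T$ on a smaller annulus, uniformly in $T$ and over $N$.
Then \eqref{parabolic} itself shows that all of these derivatives are $O(T)$.

Undoing the rescaling gives $|\nabla^j\gamma'|=O(r^{-1-j})$ for all $j$. This
proves (i) and (ii), with $\sigma_\infty=\lim_{T\to0}\hat\sigma_T$.
\end{proof}

\begin{remark}[The cone]
Up to diffeomorphisms and a constant rescaling of time, $\hat\sigma_T$ is a
solution of the Laplacian flow for $0<T<\infty$. Its curvature is $O(1/T)$, and
it emerges from $\sigma_\infty$. When $N$ is compact, $\sigma_\infty$ has an
isolated singularity whose link is the twistor space of $N$. It is a cone in the
sense of being invariant under dilations. I do not claim that its metric has the
form $\d r^2+r^2g_{\rm link}$, which is required of the cones in \cite{HN,HKP}.
\end{remark}

\begin{corollary}\label{topology}
Complete expanders of bounded curvature exist on
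\begin{enumerate}
\item[(a)] $N\times\bbR^3$, for every connected noncompact spin $4$-manifold
$N$, and hence on $Y\times\bbR^4$ for every orientable $3$-manifold $Y$;
\item[(b)] every connected spin $7$-manifold that has a proper Morse function,
bounded below, with all indices at most $2$.
\end{enumerate}
Every countable group is the fundamental group of such an expander. Every
finitely presented group is the fundamental group of a complete expander with
quadratic curvature decay and Euclidean volume growth.
\end{corollary}

\begin{proof}
A connected noncompact spin $4$-manifold is parallelizable. This gives (a).

For (b), it suffices to write the manifold as $N\times\bbR^3$. Suppose
inductively that a sublevel set is $N'\times D^3$, where $N'$ is a compact
oriented $4$-manifold with handles of index at most $2$. A new $0$-handle or
oriented $1$-handle can be put in product form. For a $2$-handle, note that, on
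each component, $\pi_1(\partial N')$ maps onto
$\pi_1(N')=\pi_1\bigl(\partial(N'\times D^3)\bigr)$. So the attaching circle is
homotopic, and hence isotopic, to one in $\partial N'\times\{0\}$. Its framing is
a product framing because $\pi_1\SO(2)\to\pi_1\SO(5)$ is onto. Taking the union
gives $N$, which is noncompact and spin.

Attaching $1$-handles and $2$-handles one at a time realizes any countable
presentation by an oriented $4$-manifold. A finite presentation is realized by a
closed one. Now apply Theorem~\ref{existence}.
\end{proof}

\subsection{Generality}
Following \cite{Bryant2}, describe a $\lambda$-soliton by the pair
$(\sigma,\beta)$, where $\beta=\tau-X\lhk\sigma$. Let $\cS^k_\lambda$ be the set
of $k$-jets of such pairs at a fixed point, for solitons defined near that point.

Theorem~1 of \cite{Bryant2} says that the quasilinear first-order system for
$(\sigma,\beta)$ is involutive, with Cartan characters independent of $\lambda$.
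By the Cartan--K\"ahler theorem and the theory of prolongation
\cite[Chapters III and VI]{BCGGG}, this has two consequences. First,
$\cS^0_\lambda$ consists of all pairs of a definite $3$-form and a $2$-form.
Second, each $\cS^{k+1}_\lambda\to\cS^k_\lambda$ is a real-analytic affine
bundle, depending analytically on $\lambda$.

\begin{theorem}\label{generality}
Let $M$ be as in Theorem~\ref{existence}, and fix a point of $M$ and an integer
$k\ge0$. The $k$-jets at that point of complete $3$-solitons on $M$ satisfying
\textup{(i)} and \textup{(ii)} contain a nonempty open subset of $\cS^k_3$.
\end{theorem}

\begin{proof}
After a compactly supported diffeomorphism, the point is the origin $o$ of one of
the charts above. Let $j_0\in\cS^k_3$ be the jet of the model.

Fix $\Gamma$. Consider pairs $e=(\gamma_e,Y_e)$, where $\gamma_e\in\cD'+\cH$ is a
periodic solution of $P_0\gamma_e=0$ and $Y_e$ is a vector field supported near
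$o$. Such a pair gives a solution
\be\label{variation}
\bigl(\d\gamma_e+\Lie_{Y_e}\sigma_0,\ W(\d\gamma_e)+[Y_e,X]\bigr)
\ee
of the linearized soliton equation. I claim that every tangent vector to
$\cS^k_3$ at $j_0$ arises in this way.

A tangent vector lifts to a formal power series solution $(\theta,\dot X)$ of the
linearized equation. An elliptic system can always be solved in formal power
series, so there is a formal $Y$ with
$$
W(\Lie_Y\sigma_0)-[Y,X]=W(\theta)-\dot X .
$$
After subtracting $(\Lie_Y\sigma_0,[Y,X])$, one has $\dot X=W(\theta)$. Write
$\theta=\d\gamma$. The linearized equation says that $P_0\gamma$ is closed, and
hence formally exact. For $1$-forms $\mu$, one has
$P_0\,\d\mu=-\d(\Delta+\Lie_X+3)\mu$. So $\gamma$ can be changed by an exact form
to make $P_0\gamma=0$. The claim now follows from Proposition~\ref{periodic}(b).

Choose a finite-dimensional space of pairs $e$ that \eqref{variation} identifies
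with $T_{j_0}\cS^k_3$. Let $\chi$ be a cutoff in $y$ at scale $\ell$, equal to
$1$ near $o$. For small $e$, the form $\gamma_1=\chi\gamma_e$ satisfies
$\|P\gamma_1\|_\cE\le\epsilon$. Take the soliton given by \eqref{solution}, pull
it back by the time-one flow of $Y_e$, and let $j(e)\in\cS^k_3$ be its jet.

Interior elliptic estimates upgrade \eqref{solution}, near $o$, to any fixed
number of derivatives. So $j$ is continuous and, in a suitable chart of $\cS^k_3$
centered at $j_0$,
$$
|j(e)-e|\le C(\epsilon+|e|^2).
$$
Fix a small radius $s$ with $Cs\le\frac14$, and then arrange that
$C\epsilon\le\frac14s$. By Brouwer's theorem, the image of the ball $|e|\le s$
contains the ball of radius $\frac12s$.
\end{proof}

\begin{remark}
Thus the $k$-jets of complete expanders on $M$ form a set of the same dimension
as the $k$-jets of local ones. It is the growth of these dimensions, modulo
diffeomorphism, that the phrase `16 functions of 6 variables' describes. The
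theorem does not say that every local soliton extends to a complete one.
\end{remark}

\section{The gradient condition}

A soliton is \emph{gradient} if $X=\nabla f$ for some function $f$. The model of
Proposition~\ref{model} is gradient. Gradient solitons satisfy the algebraic
identity $X\lhk\tau=0$; see \cite[\S4.1]{Bryant2}. Since the solitons constructed
above satisfy no such identity in general, the gradient property of the model is
easily lost.

\begin{corollary}
For every $N$, the soliton $(\hat\sigma,\hat X)$ with properties \textup{(i)} and
\textup{(ii)} can be chosen so that its metric has no nonzero local Killing
field, and so that there is no function $f$ for which $(\hat\sigma,\nabla f)$ is
a $3$-soliton.
\end{corollary}

\begin{proof}
Soliton metrics are real-analytic in harmonic coordinates~\cite{Bryant2}.
Nomizu~\cite{Nomizu} proved the following for a connected analytic Riemannian
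manifold. The germs of Killing fields at a point correspond to the pairs $(Y,S)$,
of a tangent vector and a skew endomorphism there, such that
\be\label{killing}
\nabla_Y\nabla^j\Rm+S\cdot\nabla^j\Rm=0\qquad\text{for all }j\ge0 .
\ee
Moreover, such germs continue along every path.

Let $Z_\lambda\subset\cS^k_\lambda$ be the closed analytic subset on which the
equations \eqref{killing} with $j\le k-3$ have a nonzero solution. A compact,
simply connected manifold with holonomy $\Gtwo$ \cite{Joyce} is a $0$-soliton
without local Killing fields, by Nomizu's and Bochner's theorems. So
$Z_0\ne\cS^k_0$ for some $k$. By continuity, $Z_\lambda\ne\cS^k_\lambda$ for
small $\lambda>0$, and by scaling the same holds for $\lambda=3$. The two
components of $\cS^k_3$ are exchanged by a reflection, so $Z_3$ is nowhere dense.

The condition $X\lhk\tau\ne0$ is also open and dense, because $X$ and $\tau$ are
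arbitrary on $\cS^0_3$. By Theorem~\ref{generality}, some complete soliton on $M$
has its jet outside $Z_3$ and has $\hat X\lhk\tau(\hat\sigma)\ne0$. It has no
local Killing field, and $\hat X$ is not a gradient. Any other vector field
making $\hat\sigma$ a $3$-soliton would differ from $\hat X$ by a Killing field,
so there is none.
\end{proof}

I do not know for which $N$ the manifold $\Lambda^2_+T^*N$ carries a complete
\emph{gradient} expander, nor whether every noncompact spin $7$-manifold carries
a complete expander of some kind.

\end{document}
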